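\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diam}{diam}

\title{Scaling limit and visits to the origin\\ for the planar self-repelling polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the self-repelling Brownian polymer in the plane, in its stationary regime and with an interaction of arbitrary fixed strength. We prove that it converges to a Brownian motion with explicit variance when space is scaled by $t^{1/2}(\log t)^{1/4}$, and we obtain the exact asymptotics of its mean square displacement. We also show that the time it spends near the origin before time $t$ is of order $\sqrt{\log t}$. The limit theorem is obtained by averaging approximate solutions of the resolvent equation whose errors are not small, but are almost orthogonal.
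\end{abstract}

\section{Introduction}

How does memory affect the way a random motion spreads and comes back? For the elephant random walk on the line, Bertoin \cite{Ber} determined the scaling limit of the number of zeros, and pointed to the plane as the place where new ideas would be needed. Recurrence of the planar elephant has since been settled by Qin \cite{Qin}. Curien and Laulin \cite{CL} gave another proof in the diffusive regime, by comparing the elephant with the simple random walk on each time scale. No such comparison is at hand when the memory concerns the places visited rather than the steps taken.

The basic model of this kind is the self-repelling Brownian polymer \cite{NRW,DR}, the continuous version of the true self-avoiding walk of Amit, Parisi and Peliti \cite{APP}. It is the process in $\R^2$ defined by $X_0=0$ and
\begin{equation}\label{E:sde}
\dd X_t=\sqrt2\,\dd B_t+\Big(\omega(X_t)-\int_0^t\nabla V(X_t-X_s)\,\dd s\Big)\dd t ,
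\end{equation}
where $B$ is a standard Brownian motion. We assume throughout that $V=U*U$, where $U$ is a radial Schwartz function with $\hat U(p)=\int\e^{-ip\cdot x}U(x)\dd x>0$. Any positive multiple of an isotropic Gaussian density is an example. As in \cite{HTV,TV,CG}, the initial profile $\omega$ is taken from the stationary law. That is, $\omega$ is a centered Gaussian field, independent of $B$, whose covariance matrix has Fourier transform $\hat V(p)\,p\otimes p/|p|^2$.

In dimensions three and higher the polymer is diffusive \cite{HTV}. In the plane, a logarithmic correction was predicted in \cite{APP}, and its exponent was disputed in the physics literature; see \cite{OP} and the survey \cite{Toth}. T\'oth and Valk\'o \cite{TV} conjectured that $\E|X_t|^2$ has order $t\sqrt{\log t}$, and proved that it lies between $t\log\log t$ and $t\log t$ in the sense of Laplace transforms. Cannizzaro and Giles \cite{CG} proved an invariance principle at weak coupling, that is, when $V$ is divided by the logarithm of the time horizon. At fixed coupling, sharp results are known for two related models: the diffusion in the curl of the Gaussian free field \cite{CHT,CMOW,ABK}, which has no memory, and the stochastic Burgers equation \cite{CMT}.

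Our main result, Theorem \ref{T:main}, is the scaling limit of the polymer for fixed $V$. With $W$ a standard planar Brownian motion,
\begin{equation}\label{E:clt}
\Big(\frac{X_{Tt}}{T^{1/2}(\log T)^{1/4}}\Big)_{t\ge0}\Longrightarrow(\sigma W_t)_{t\ge0}\quad\text{as }T\to\infty,
\qquad \sigma^2=\sqrt{\hat V(0)/\pi},
\end{equation}
and moreover
\begin{equation}\label{E:msd}
\E|X_t|^2\sim2\sigma^2\,t\sqrt{\log t}\qquad\text{as }t\to\infty.
\end{equation}
Along the way we count the visits to the origin. Theorem \ref{T:zeros} shows that
\[
Z(t)=\int_0^t\one_{\{|X_s|\le1\}}\dd s
\]
has order $\sqrt{\log t}$, both in mean and in probability. For planar Brownian motion the order is $\log t$.

We work with the resolvent of the environment seen from the polymer, as in \cite{LQSY,TV}. We first build an explicit chaos expansion in which each wave number is much larger than the previous one. Expansions with a scale-dependent diffusivity are used in \cite{CMOW,CG,CMT}. The obstacle specific to the polymer is that a new wave number can cancel the sum of the earlier ones; this is the ``nuisance region'' of \cite{CG}. We shape the expansion so that this effect cancels in every chaos, which extends an observation made in \cite{TV} for the first chaos.

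The expansion gives orders of magnitude, but no more. Its error is as large as the solution itself and sits at the scale of $V$, where nothing is perturbative. We therefore solve the small scales exactly. The exact solution keeps a long-range dependence on the environment that the polymer has left behind. We isolate this dependence in a \emph{potential} and bound it sharply, but it still causes an error of the same order as the solution. The last idea is that the errors coming from different choices of the boundary between small and large scales are almost orthogonal, so that averaging removes them.

Section 2 sets up the chaos decomposition, and Section 3 constructs the explicit expansion. Visits to the origin are counted in Section 4, and Section 5 proves \eqref{E:clt} and \eqref{E:msd}. Our arguments use stationarity in an essential way, and the case $\omega=0$ remains open. We also do not know whether $Z(t)/\sqrt{\log t}$ converges in law.

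\textsl{Throughout, $\lambda=\e^{-2\Lambda}$ is a small parameter. The letter $c$ stands for positive constants that depend only on $V$ and may change from line to line. A quantity is called negligible if it is $O(\Lambda^{-m})$ for every $m$. We set $g=\lceil\Lambda^{1/100}\rceil$, so that $\exp(c\log^3\Lambda-g/2)$ is negligible.}

\section{Background on the environment process}

The environment seen from the polymer is
\[
\eta_t(x)=\omega(X_t+x)-\int_0^t\nabla V(X_t+x-X_s)\dd s,
\]
so that $X_t=\sqrt2B_t+\int_0^t\eta_s(0)\dd s$. We borrow two facts from \cite{HTV}; see \cite[Sections 1.3 and 2.1]{TV} and \cite[Section 2.1]{CG} for the plane. First, $\eta$ is a stationary Markov process. Second, its generator acts on polynomial cylinder functions as the operator $G_0$ described next.

Write $\omega(x)=-i\int b(p)\e^{ip\cdot x}\xi(\dd p)$, where $\xi$ is a Hermitian white noise and
\[
b(p)=\frac{\hat U(p)}{2\pi}\,\frac p{|p|}.
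\]
We identify a square integrable function $f$ of $\omega$ with its sequence of symmetric chaos kernels, so $\|f\|^2=\sum_n n!\int|f_n|^2$. We call $n$ the \emph{degree} and $\bp=(p_1,\dots,p_n)$ the \emph{momenta}. A non-symmetric kernel stands for its symmetrization. If at most $m$ permutations of any $\bp$ lie in its support, then its squared norm is at most $m\int|f_n|^2$, with equality for $m=1$.

Given $k\in\R^2$, consider the multipliers $P=k+\sum p_i$ and $\tau=\sum|p_i|$. For scalar $f$ and vector-valued $F$, define the mutually adjoint operators
\[
(bf)(\bp)=\sum_{j=1}^{n+1}\int b(q)f(p_1,\dots,p_{j-1},q,p_j,\dots,p_n)\dd q,\qquad (b^*\!\cdot F)(\bp,q)=b(q)\cdot F(\bp).
\]
We say that they annihilate and create the momentum $q$. Then
\[
A_+f=b^*\!\cdot Pf,\qquad A_-f=-P\cdot bf,\qquad A=A_++A_-,\qquad G_k=-|P|^2+A .
\]
Note that $A$ is antisymmetric. If $0\le\chi\le1$, a superscript $\chi$ means that $b(q)$ is replaced by $\chi(q)b(q)$, and $N_\chi$ is the number of momenta in $\{\chi\ne0\}$.

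Put $\la P\ra=(\lambda+|P|^2)^{1/2}$ and $\|f\|_\pm=\|\la P\ra^{\pm1}f\|$. The \emph{shells} are the multipliers
\[
\one_0=\one_{\{\la P\ra>\e^{-1}\}},\qquad \one_a=\one_{\{\e^{-a-1}<\la P\ra\le\e^{-a}\}}\quad(a\ge1).
\]
Let $\mathcal C$ be the space of functions of finite degree with $\|f\|_+<\infty$. Lemmas \ref{L:basic}, \ref{L:exch} and \ref{L:dress} below hold, with the same proofs, if $\lambda$ is replaced in $\la P\ra$ by any $\lambda_*\in[\e^{-2\Lambda^2},\lambda]$.

\begin{lemma}\label{L:basic}
\begin{enumerate}
\item[(i)] For every shell,
\[
\|b^\chi\one_af\|\le c\|N_\chi^{1/2}\one_af\|_+,\qquad \|\one_ab^{\chi*}\!\cdot F\|_-\le c\|(N_\chi+1)^{1/2}F\|.
\]
This remains true if $b(q)$ is multiplied by a bounded function of $q$ and $P$.
\item[(ii)] If $\chi$ vanishes for $|q|>\epsilon$ and $f$ has degree at most $\Lambda$, then $\|b^\chi f\|+\|A^\chi_\pm f\|_-\le\Lambda^c\epsilon\|f\|$.
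\item[(iii)] If $z(\bp,q)$ is symmetric in $\bp$, then
\[
\|f(\bp)z(\bp,q)\|\le\Big\|f\cdot\Big(\int|z(\cdot,q)|^2(1+\tau/|q|)\dd q\Big)^{1/2}\Big\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (i) follows from Cauchy--Schwarz in $q$, since $\int|b(q)|^2\one_a(P+q)\la P+q\ra^{-2}\dd q\le c$. The second is its dual. For (ii), use $\int|\chi b|^2\le c\epsilon^2$. This treats $b^\chi$ and $A_-^\chi$, and also $A_+^\chi$ on $\{|P|>2\epsilon\}$, where $|P|\le2|P+q|$. On $\{|P|\le2\epsilon\}$, sum (i) over the shells. For (iii), the symmetrization is a sum over the choice of the momentum $p_j$ which plays the role of $q$. Apply Cauchy--Schwarz to this sum with weights $|p_j|/\sum_i|p_i|$.
\end{proof}

The factor $N_\chi$ disappears when the created momenta are much larger than $P$. Given $\rho_0>0$, call a kernel $z(q_1,\dots,q_m)$ \emph{tame} if $1\le m\le\log^2\Lambda$ and
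\[
|z|\le c^m\prod_i\mu(q_i),\qquad \mu(q)=\frac{\hat U(q)}{|q|+\rho_0}.
\]
A function is tame if it has a tame kernel in each degree.

\begin{lemma}\label{L:exch}
Suppose $\Lambda^{1/10}/4\le\log(1/\rho_0)\le\Lambda$. Let $f$ have degree at most $\Lambda$ and be supported in $\{|P|\le\rho_0^2\}$, and let $z_P$ be tame uniformly in $P$. Set $F(\bp,\mathbf q)=f(\bp)z_{P(\bp)}(\mathbf q)$. Then
\[
\|F\|^2\le\big(\sup_P\|z_P\|^2+\rho_0^{1/2}\big)\|f\|^2,
\]
and the part of $bF$ in which one of the $\bp$-variables is annihilated has norm at most $\rho_0^{3/2}\|f\|$.
\end{lemma}

\begin{proof}
Expand $\|F\|^2$ as a sum over matchings of the variables of two copies of $F$. The matchings which pair $\bp$-variables only with $\bp$-variables contribute at most $\sup\|z_P\|^2\|f\|^2$. In any other matching, a $\mathbf q$-variable of one copy is a $\bp$-variable of the other. Given the remaining variables it is confined to a disc of radius $\rho_0^2$, on which $\int\mu^2\le c\rho_0^2$. Cauchy--Schwarz then gains a factor $\rho_0$. The other integrals, for which $\int\mu^2\le c\Lambda$, and the number of matchings cost a factor $\exp(c\log^3\Lambda)$ relative to $\|f\|^2$. In the second claim the annihilated variable ranges over a disc of radius $\rho_0^2$, which gains a factor $\rho_0^2$ at the same cost.
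\end{proof}

In particular, for such $\rho_0$ and for $F$ of degree at most $\Lambda$,
\begin{equation}\label{E:noN}
\|\one_ab^{\chi*}\!\cdot F\|_-\le c\|F\|\quad\text{if $F$ lives on $\{|P|\le\rho_0^2\}$ and $\chi$ on $\{|q|\ge\rho_0\}$.}
\end{equation}

Finally we introduce the resolvent
\[
Rh(\omega)=\int_0^\infty\e^{-\lambda t}\,\E\big(\e^{ik\cdot X_t}h(\eta_t)\mid\omega\big)\dd t .
\]
Let $J$ denote multiplication by $(-1)^n$ in degree $n$, that is, $Jf(\omega)=f(-\omega)$.

\begin{lemma}\label{L:res}
The operator $R$ extends so that $\|Rh\|_+\le\|h\|_-$, and $R^*=JRJ$. For $w\in\mathcal C$ and square integrable $h$,
\[
R(\lambda-G_k)w=w,\qquad \|Rh\|_+^2=\mathrm{Re}\la h,Rh\ra,\qquad \la h,w\ra=\big\la Rh,(\la P\ra^2+A)w\big\ra .
\]
\end{lemma}

\begin{proof}
For cylinder polynomials $w$, the first identity is It\^o's formula, and $\mathrm{Re}\la w,(\lambda-G_k)w\ra=\|w\|_+^2$. All the claims follow by continuity once we know that the functions $(\lambda-G_k)w$ are dense. If $v$ is orthogonal to them, then $\la P\ra^2v_n=-A_+v_{n-1}-A_-v_{n+1}$, which implies $\|v_n\|_+<\infty$. Test this against $\chi_n^2v_n$ with $\chi_n=(1-n/m)_+$, and use $\|A_+v_n\|\le c\sqrt{n+1}\,\|v_n\|_+$. This gives $\sum\chi_n^2\|v_n\|_+^2\le c\|v\|^2/m$, so $v=0$.
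\end{proof}

\section{Lacunary expansions}

Set $\gamma=\hat V(0)/4\pi$. We fix a large constant $K$ and a small constant $\rho_*$, to be chosen below. The expansion has parameters $d\ge1$ and $\e^{-\Lambda}\le\rho_0<\rho_1\le\rho_*$. The diffusivity attached to the wave number $\rho$ is
\[
D(\rho)=\Big(d^2+2\gamma\log_+\frac{\rho_1}{\rho\vee\rho_0}\Big)^{1/2},
\]
so that $-\rho D'=\gamma/D$ on $(\rho_0,\rho_1)$. Let $\theta_0(x)=\min(1,(x-1)_+)$, and put
\[
\theta(P,r)=\theta_0\Big(\frac{|r|}{K(|P|\vee\rho_0)}\Big)\theta_0\Big(\frac{\rho_1}{|r|}\Big),\qquad
\psi_P(r)=\frac{\theta(P,r)\,P\cdot r}{D(|r|)},
\]
\[
m(P,p)=\frac{\psi_P(p+P/2)}{|P+p|^2}.
\]
The essential features are that $\psi_P$ is odd and that it is evaluated at the midpoint $r=p+P/2$. For $|k|\le\rho_0$ we set $P_j=k+p_1+\dots+p_j$, $w_0=1$ and
\[
w_n(\bp)=\prod_{j=1}^nm(P_{j-1},p_j)\,\frac{|b(p_j)|}{|p_j|},\qquad E_n=\|Pw_n\|^2 .
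\]
On the support of $w_n$ we have $\rho_0\le|p_j|,|P_j|\le1.1\rho_1$ for $j\ge1$, as well as $|P_j-p_j|\le2|p_j|/K$ and $|p_{j+1}|\ge K|p_j|/2$. With $\chi=\one_{\{|q|\le2\rho_1\}}$, the errors are
\[
y_n=A_+^\chi w_{n-1}+A_-w_{n+1}-d|P|^2w_n,\qquad n\ge1.
\]
For $\ell\ge0$, the $\ell$-th \emph{block} is the set of $p$ with $|p|\le2\rho_1$ and $2^\ell d\le D(|p|)<2^{\ell+1}d$. We write $N_\ell$ for the number of momenta in it.

\begin{proposition}\label{P:chain}
\begin{enumerate}
\item[(i)] $A_-w_1=-I(k)$, where $I(k)=|k|^2(D(0)-d+O(1))$.
\item[(ii)] Both $\sum_nE_n$ and, for each $\ell$, $\sum_n\|N_\ell^{1/2}Pw_n\|^2$ are at most $c|k|^2D(0)/d$. Moreover $E_n\le|k|^2(c\log\Lambda)^n/n!$.
\item[(iii)] $\big\|y_1/(|P|+\rho_0)\big\|^2+\sum_{n\ge2}\big\|y_n/|P|\big\|^2\le c\sum_nE_n$.
\item[(iv)] For $1\le n\le\log^2\Lambda$, the functions in (iii) and $|P|w_n$ are $|k|$ times tame functions.
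\end{enumerate}
If $\rho_1=\rho_*$, then (iii) and (iv) also hold with $\chi=1$. In general, creating in addition momenta with $2\rho_1<|q|\le\rho_2$ adds at most $c\log(\rho_2/\rho_1)\sum E_n$ to the bound in (iii).
\end{proposition}

\begin{proof}
In this proof we divide every kernel by $\prod|b(p_j)|/|p_j|$ and integrate against $\nu(\dd p)=\hat V(p)(2\pi|p|)^{-2}\dd p$. Then $b(q)$ becomes $q$ in the definition of $A_\pm$. We write $r=p+P/2$ and $\rho=|r|$.

(i) For any $P$, let $I(P)=\int(p\cdot P)m(P,p)\nu(\dd p)$. Replacing $p$ and $P+p$ by $r$, and $\hat V(p)$ by $\hat V(0)$, changes this by at most $c|P|^2\int_{K|P|\le\rho\le\rho_1}(|P|/\rho+\rho)\dd\rho/\rho$. Integrating over the angle, we get
\begin{equation}\label{E:I}
I(P)=|P|^2\Big(\int\theta\,\frac{\gamma\,\dd\rho}{\rho D(\rho)}+O(1)\Big)=|P|^2\big(D(|P|)-d+O(1)\big).
\end{equation}

(ii) The ratio $E_n/|k|^2$ is the mass of the $n$-th iterate of the kernel
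\[
\mathsf k(P,\dd p)=|P|^{-2}|P+p|^2m(P,p)^2\nu(\dd p).
\]
The marginal of this kernel in $\rho$ lives on $[K(|P|\vee\rho_0),\rho_1]$ and is at most
\[
\big(1+c|P|/\rho+c\rho\big)\frac{\gamma\,\dd\rho}{\rho D(\rho)^2},
\]
with $c$ independent of $K$ and $\rho_*$. The successive values of $\rho$ increase, and this gives the last bound in (ii).

Let $\beta(\rho)=2$ if $\rho$ is within a factor $2$ of the radii of the $\ell$-th block, and $\beta(\rho)=1$ otherwise. Put
\[
\Phi(\rho)=2\exp\int_{\rho\vee\rho_0\le x\le\rho_1}\frac{\beta(x)\gamma\,\dd x}{xD(x)^2}\le\frac{cD(\rho)}d .
\]
Since $\Phi(|P+p|)\le(1+c|P|/\rho)\Phi(\rho)$, we have
\[
\int\beta(\rho)\Phi(|P+p|)\,\mathsf k(P,\dd p)\le\Phi(|P|)-2+c(K^{-1}+\rho_*)\le\Phi(|P|)-1
\]
for $K$ large and $\rho_*$ small. By iteration, $\sum_n\|2^{N_\ell/2}Pw_n\|^2\le|k|^2\Phi(|k|)$, which proves (ii). Where $\theta=1$, the marginal is also at least $c^{-1}\dd\rho/(\rho D^2)$. Hence
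\begin{equation}\label{E:lower}
\int_{|P|\vee\rho_0\le|p|\le3\rho_1}\frac{\nu(\dd p)}{D(|p|)^2}\le c\Big(1+\int\mathsf k(P,\dd p)\Big).
\end{equation}

(iii) Annihilating the last momentum of $w_{n+1}$ gives $-I(P_n)w_n$. By \eqref{E:I},
\[
y_n=w_{n-1}\,z(P_{n-1},p_n)+O(|P_n|^2|w_n|)+\sum_{j=1}^nT_{n,j}.
\]
Here $T_{n,j}$ comes from annihilating the $j$-th momentum, and, with $\theta=\theta(P,q+P/2)$,
\[
z(P,q)=(\chi(q)-\theta)\,q\cdot P-\theta|P|^2/2 .
\]
The middle term contributes $cE_n$.

Since $|m(P,p)|\le2|P|/(|P+p|D(\rho))$, the product defining $w_{n+1}$ telescopes. Using $\int_{|q|\le|p_j|}|q|\nu(\dd q)\le c|p_j|$, we get
\[
\frac{|T_{n,j}|}{|P_n|}\le c\,2^{n-j}|P_{j-1}w_{j-1}|\,\frac{|p_j|}{|p_n|D(|p_j|)} .
\]
For $K$ large, $\int_{|p'|\ge K|p|/2}4|p|^2|p'|^{-2}\nu(\dd p')\le1/4$. With \eqref{E:lower} this yields $\|T_{n,j}/|P|\|\le c2^{j-n}(E_{j-1}+E_j)^{1/2}$, which sums as required.

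It remains to treat the term containing $z$. Write $P=P_{n-1}$ and $q=p_n$. For $n=1$, a direct estimate gives $\int z(k,q)^2(|k+q|+\rho_0)^{-2}\nu(\dd q)\le c|k|^2$. For $n\ge2$, write also $P'=P_{n-2}$, $p=p_{n-1}$ and $Q=P'+p+q$, and consider the set
\[
\mathcal R=\{|Q|\le|p-q|/10\},
\]
which is symmetric in $p$ and $q$. Outside $\mathcal R$ we have $|P+q|\ge|P|/10$, and so
\[
\frac{|z(P,q)|}{|P+q|}\le c\min\Big(|q|,\frac{|P|^2}{|q|}\Big)+c|P|\one_{\{\rho_1/4\le|q|\le2\rho_1\}}.
\]
Since $\tau\le c|P|$ on the support of $w_{n-1}$, Lemma \ref{L:basic}(iii) bounds this contribution by $cE_{n-1}$.

On $\mathcal R$ we have $|P+q|\le|P|/4$, and hence $z(P,q)=q\cdot P=Q\cdot P-|P|^2$. With $r=p+P'/2$, the kernel is therefore
\[
w_{n-2}\,\psi_{P'}(r)\big(-1+O(|Q|/|r|)\big).
\]
Exchanging $p$ and $q$ turns $r$ into $Q-r$. As $\psi_{P'}$ is odd,
\[
|\psi_{P'}(r)+\psi_{P'}(Q-r)|\le c|Q||P'|/D(|r|).
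\]
Thus, after symmetrizing in $(p,q)$ and dividing by $|Q|$, the kernel is at most $c|P'w_{n-2}|/D(|p|)$. On its support, $p$ and $q$ are comparable and are the two largest momenta. By \eqref{E:lower} it contributes at most $c(E_{n-2}+E_{n-1})$.

The pointwise bounds above and $|P_nw_n|\le2^n|k|$ prove (iv). Finally, a created momentum with $|q|>2\rho_1$ is the largest one, and $|q\cdot P|/|P+q|\le3|P|$. This gives the last two assertions.
\end{proof}

From now on the expansion is stopped at degree $\lfloor\log^2\Lambda\rfloor-1$. By (ii) and Lemma \ref{L:basic}(i), this creates only negligible errors. The \emph{full expansion} is the one with $d=1$, $\rho_1=\rho_*$ and $\chi=1$.

We shall need its linearization. Take $k=te$ for a unit vector $e$, divide by $t$, and let $t\to0$. By Fatou's lemma we obtain $w'=\sum_{n\ge1}w_n'$ and $y_n'$ which satisfy the bounds of Proposition \ref{P:chain} with $|k|$ replaced by $1$. Moreover, up to a negligible term,
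\begin{equation}\label{E:lin}
e\cdot b(q)+G_0w'=\sum_{n\ge1}y_n',\qquad \la e\cdot b,w_1'\ra=D(0)+O(1).
\end{equation}

The odd part of the full expansion can be attached to any slowly varying function. It shows that such functions feel a large diffusivity.

\begin{lemma}\label{L:dress}
Let $\Lambda^{1/10}\le s\le\Lambda$. Let $f$ have degree at most $\Lambda$, be supported in $\{|P|\le\e^{-s}\}$, and satisfy $\|Pf\|<\infty$. Define
\[
(Of)(\bp,\mathbf q)=f(\bp)\sum_{n\text{ odd}}w_n(\mathbf q),
\]
using the full expansion with $\rho_0=\e^{-s/4}$ and with $P(\bp)$ in place of $k$. Then $I(P)\ge c^{-1}\sqrt s\,|P|^2$, the function $Of$ is supported in $\{|P|\ge\e^{-s/4}\}$, and
\[
\|Of\|_++\|AOf+I(P)f\|_-\le cs^{1/4}\|Pf\| .
\]
Up to errors negligible compared with $\|Pf\|$, both $\la P\ra Of$ and $\la P\ra^{-1}(AOf+I(P)f)$ have the form $(|P|f)(\bp)\,z_{P(\bp)}(\mathbf q)$ with $z_P$ tame.
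\end{lemma}

\begin{proof}
Creation, together with annihilation of the $\mathbf q$-variables, turns $Of$ into
\[
-I(P)f+f\cdot\sum_{n\ge2\text{ even}}(y_n+|P_n|^2w_n),
\]
up to the truncation error. Apply Proposition \ref{P:chain} and the first part of Lemma \ref{L:exch}. Since $w_n/|k|$ is $\rho_0^{-1}$ times a tame kernel, the second part of that lemma shows that annihilation of the $\bp$-variables is negligible.
\end{proof}

It is convenient to measure errors with the seminorm
\[
\|h\|_*=\inf_o\big(\|o\|_++\|h+Ao\|_-\big),
\]
where $o\in\mathcal C$ has no component of degree $0$ or $1$. Let $h$ have degrees between $1$ and $\Lambda$. For $s$ as in Lemma \ref{L:dress}, the choice $o=O(h/I(P))$ gives
\begin{equation}\label{E:star1}
\|h\|_*\le cs^{-1/4}\big\|h/|P|\big\|\qquad\text{if $h$ is supported in $\{|P|\le\e^{-s}\}$.}
\end{equation}
We apply this to the groups of shells $s\le a<2s$, for dyadic $s\ge\Lambda^{1/10}$. On the earlier shells and on the last two we use $\|h\|_*\le\|h\|_-$ instead. This gives
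\begin{equation}\label{E:star2}
\|h\|_*\le c\Lambda^{1/4}\max_a\|\one_ah\|_- .
\end{equation}

\section{Counting the visits to the origin}

These estimates already determine the size of the occupation time $Z(t)$.

\begin{theorem}\label{T:zeros}
For all $t\ge2$ and $m\ge1$,
\[
c^{-1}\sqrt{\log t}\le\E Z(t)\le c\sqrt{\log t},\qquad \P(Z(t)\le m)\le\frac{cm}{\sqrt{\log t}} .
\]
In particular $Z(t)/\sqrt{\log t}$ is tight in $(0,\infty)$, and $Z(\infty)=\infty$ a.s.
\end{theorem}

\begin{proof}
We may assume that $t$ is large, and we take $\lambda=1/t$. By Lemma \ref{L:res},
\[
\int_0^\infty\e^{-\lambda s}\,\E\,\e^{ik\cdot X_s}\dd s=\|R1\|_+^2\le\frac1{\lambda+|k|^2}.
\]
Suppose $|k|=\e^{-s}$ with $\Lambda^{1/10}\le s\le\Lambda$, and let $o=O(1/I(k))$. Then $R1=o+R(1+Ao-\la P\ra^2o)$, so $\|R1\|_+^2\le cs^{-1/2}|k|^{-2}$. Integrating these bounds in $k$ against a Gaussian weight gives $\E Z(t)\le c\sqrt\Lambda$.

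For the lower tail we use a Dirichlet principle, in the spirit of \cite{GL}. Consider the profile
\begin{equation}\label{E:zeta}
\zeta(x)=\frac1{\pi\Lambda}\int_{\e^{-\Lambda}\le|k|\le\e^{-\Lambda/2}}\frac{\e^{ik\cdot x}}{|k|^2}\dd k,
\end{equation}
which satisfies $\zeta(0)=1$ and $\int(\lambda\zeta^2+|\nabla\zeta|^2)\le c/\Lambda$. We work with square integrable functions of $(x,\omega)$. After a Fourier transform in $x$, the resolvent of $(x+X_t,\eta_t)$ acts as $R$ for each $k$, and Lemma \ref{L:res} carries over.

Lemma \ref{L:basic}(i) and the proof of \eqref{E:star2} provide $o_k$, supported in $\{|P|\ge\e^{-\Lambda/4}\}$, with $\|o_k\|_++\|A(1+o_k)\|_-\le c\Lambda^{1/4}|k|$. Define $f(x,\omega)$ by inserting the factor $1+o_k$ in the integral \eqref{E:zeta}. Then $\|f\|_++\|Af\|_-\le c\Lambda^{-1/4}$. Moreover $\sup_{|x|\le1}\|f(x,\cdot)-1\|$ is negligible, because $\|o_k\|\le c\Lambda^{1/4}\e^{-\Lambda/4}$.

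Let $\one_{\mathrm D}$ be the indicator of $\{|x|\le1/2\}$, let $S$ be an independent exponential time with rate $\lambda$, and set
\[
u(x,\omega)=1-\E\Big(\exp\Big(-\frac1m\int_0^S\one_{\mathrm D}(x+X_s)\dd s\Big)\,\Big|\,\omega\Big).
\]
The Markov property gives $u=Rh$ with $h=m^{-1}\one_{\mathrm D}(1-u)$. Hence $\|u\|_+^2=\la h,u\ra\le\la h,1\ra$. Up to a negligible term,
\[
\la h,1\ra=\la h,f\ra=\big\la u,(\la P\ra^2+A)f\big\ra,
\]
and the right side is at most $c\Lambda^{-1/4}\la h,1\ra^{1/2}$ in modulus. So $\la h,1\ra\le c\Lambda^{-1/2}$. For $|x|\le1/2$, the time integral defining $u$ is at most $Z(S)$. It follows that $\E\,\e^{-Z(S)/m}\le cm\Lambda^{-1/2}$. Restricting to $\{S\le t\}$ gives the tail bound, which in turn gives the lower bound on $\E Z(t)$.
\end{proof}

\section{Scaling limit for the polymer}

We now come to the main result. Recall that $\sigma^2=(\hat V(0)/\pi)^{1/2}=2\sqrt\gamma$.

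\begin{theorem}\label{T:main}
The convergence \eqref{E:clt} holds in law for the topology of locally uniform convergence. The finite dimensional distributions also converge conditionally on $\omega$, in probability. Moreover, \eqref{E:msd} holds.
\end{theorem}

In the next two subsections we fix $\delta\in(0,1/4]$ and set $s_0=\delta\Lambda$. Constants $c$ do not depend on $\delta$. Terms which are $o(1)$ or negligible may depend on it, and $\Lambda$ is large in terms of $\delta$.

\subsection{A corrector for the small scales}

Here $k=0$, and we also write $Q=\sum p_i$ for $P$. We represent a kernel in space by
\[
f(x;Y)=(2\pi)^{-n}\int f(\bp)\,\e^{i\sum p_j\cdot(x-y_j)}\dd\bp,\qquad Y=\{y_1,\dots,y_n\}.
\]
This function is invariant under common translations of $x$ and $Y$, and $P=-i\nabla_x$. Let $\bar y$ be the barycenter of $Y$. For a translation invariant function $\varpi(Y)$, set
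\[
\tn\varpi^2=\sum_nn!\int_{\{\bar y=0\}}|\varpi|^2 ,
\]
with the measure normalized so that $\|f\|=\tn{\,\|f(\cdot\,;Y)\|_{L^2}}$ in positive degrees. A \emph{potential} is a symmetric such function with degrees at least $2$.

Creation multiplies by $\check b(x-y)$, where $\check b$ is the spatial form of $b$. Annihilation integrates one variable $y$ against the conjugate of $\check b(x-y)$. It therefore makes sense on potentials when $\check b$ is integrable.

Let $N=\lfloor\Lambda^{0.6}\rfloor$. Given $\kappa$, let $L=\e^{2g}/\kappa$. Let $\chi_1$ be a rescaled smooth radial cutoff, equal to $0$ for $|q|\le\kappa\e^{-g}$ and to $1$ for $|q|\ge2\kappa\e^{-g}$. Write $b^1=\chi_1b$.

\begin{proposition}\label{P:corr}
There exist $\kappa=\e^{-s_0+o(\Lambda)}\ge\e^{-s_0+3g}$, a number $d$, functions $v^e\in\mathcal C$ and potentials $\varpi^e$ with the following properties. Both $v^e$ and $\varpi^e$ are linear in $e\in\R^2$ and have degrees between $1$ and $N$. For $|e|=1$:
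\begin{enumerate}
\item[(i)] The component of $b^1v^e$ of degree $0$ is $(d-1)e$, and $c^{-1}\sqrt{s_0}\le d\le c\sqrt{s_0}$.
\item[(ii)] $\|v^e\|\le\Lambda/\kappa$ and $\tn{\varpi^e}^2\le cs_0$, and $\varpi^e$ vanishes when $\diam Y>2L$.
\item[(iii)] Let $h^e=e\cdot b^1(q)+b^{1*}\!\cdot Qv^e$, and let $j^e$ be the part of $Qv^e+b^1v^e+b^1\varpi^e$ of positive degree. Let $|k|\le\kappa\e^{-3g}$, and define shells and norms with $P=k+Q$. Then, uniformly in $k$ and $a$,
\[
\|\one_a(h^e-P\cdot j^e)\|_-^2=o(1),
\]
except in a fixed range of $O(g)$ shells with $a=s_0+o(\Lambda)$. There the left side is at most $c\Lambda^{0.64}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $M=M(\Lambda)\to\infty$ so slowly that $M\le\log\Lambda$ and $\hat U\ge\Lambda^{-1/10}$ on $\{|q|\le M+1\}$. Put $\Lambda_*=\Lambda\sqrt M$ and $\lambda_*=\e^{-2\Lambda_*}$. Until the last paragraph of the proof, shells and norms are defined with $\lambda_*$. The construction commutes with rotations and reflections, so we fix $e$ and drop it from the notation.

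\medskip\noindent\emph{Step 1: an exact solution.}
Let $b^0=b\one_{\{|q|\ge\e^{-s_0}\}}$ and $f=e\cdot b^0$. Consider the functions in $\mathcal C$ of degree at most $N$ whose momenta all have size at least $\e^{-s_0}$. By the Lax--Milgram theorem, one of them satisfies
\begin{equation}\label{E:phi}
f+b^{0*}\!\cdot P\varphi-P\cdot(P\varphi+b\varphi)=\lambda_*\varphi\qquad\text{in degrees at most }N.
\end{equation}
It has no component of degree $0$. We claim that
\begin{equation}\label{E:energy}
c^{-1}\sqrt{s_0}\le\la f,\varphi\ra=\|\varphi\|_+^2\le\|(1+\tau)^{1/2}\varphi\|_+^2\le c\sqrt{s_0}.
\end{equation}
Use \eqref{E:lin} with $\rho_0=\e^{-s_0}$. Coercivity gives $\|\varphi-w'\|_+\le cs_0^{1/4}$, and so $\|\varphi\|_+\le cs_0^{1/4}$. Testing \eqref{E:phi} against the odd part of $w'$ gives $\sqrt{s_0}\le cs_0^{1/4}\|\varphi\|_+$.

For the weighted bound, let $\mathsf w=\min(m,1+\tau+|P|)$. Testing against $\mathsf w\varphi$ gives
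\[
\|\mathsf w^{1/2}\varphi\|_+^2=\la f,\mathsf w\varphi\ra+\la\varphi,(\mathsf wA_+-A_+\mathsf w)\varphi\ra .
\]
Creating $q$ increases $\tau+|P|$ by an amount between $0$ and $2|P+q|$. By Lemma \ref{L:basic}(iii), the last term is therefore at most $c\|\varphi\|_+\|\mathsf w^{1/2}\varphi\|_+$. Also $\la f,\mathsf w\varphi\ra\le\|\varphi\|_+^2+c\|\varphi\|_+$. Letting $m\to\infty$ proves \eqref{E:energy}.

Next, let $\mathcal E$ be a set of configurations of momenta which is stable under adding momenta. Let $\varphi'$ be the part of $\one_{\mathcal E}\varphi$ of degree at most $N/2+1$. For $\Lambda^{1/10}\le s\le s_0$, test \eqref{E:phi} against $O(\one_{\{|P|\le\e^{-s}\}}\varphi')$, which is orthogonal to $f$. Lemma \ref{L:dress} gives, up to a negligible term,
\[
\|P\one_{\{|P|\le\e^{-s}\}}\varphi'\|\le cs^{-1/4}\|\one_{\mathcal E}\varphi\|_+ .
\]
We group the shells as in \eqref{E:star2} and use Cauchy--Schwarz. Again up to negligible terms,
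\begin{equation}\label{E:sums}
\sum_{a\le s_0+1}\|\one_a\varphi'\|_+\le cs_0^{1/4}\|\one_{\mathcal E}\varphi\|_+,\qquad
\sum_a\|\one_a\varphi'\|_+\le c\Lambda_*^{1/2}s_0^{-1/4}\|\one_{\mathcal E}\varphi\|_+ .
\end{equation}

Let $S_n=\sum_{m>n}\|\varphi_m\|_+^2$. By \eqref{E:phi}, $S_m=\la\varphi_{m+1},A_+\varphi_m\ra$ for $m\ge1$. Sum this over $n<m\le2n\le N/2$, and use Lemma \ref{L:basic}(i) and \eqref{E:sums} with $\mathcal E=\{\text{degree}>n\}$. We get $S_{2n}\le n^{-1/2}\Lambda^{0.26}S_n$, up to a negligible term. Iterating from $n\approx\Lambda^{0.55}$ shows that $S_{N/2}$ is negligible. So the restriction on the degree of $\varphi'$ can be dropped. Terms of degree $N+1$ are negligible for the same reason, and we omit them below. We have obtained
\begin{gather}
\|P\one_{\{|P|\le\e^{-s}\}}\varphi\|^2\le c\sqrt{s_0/s}\qquad(\Lambda^{1/10}\le s\le s_0),\label{E:enh}\\
\begin{gathered}
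\sum_{a\le s_0+1}\|\one_a\varphi\|_+\le c\sqrt{s_0},\qquad \sum_a\|\one_a\varphi\|_+\le\Lambda^{0.51},\\
\sum_a\|\one_a\one_{\{\tau>M\}}\varphi\|_+\le c\Lambda^{1/2}M^{-1/4}=o(\sqrt{s_0}).
\end{gathered}\label{E:l1}
\end{gather}

By \eqref{E:l1} and the dual of \eqref{E:noN}, $\|\one_{\{|P|\le\e^{-2s_0}\}}b\varphi\|^2\le cs_0$. Then \eqref{E:phi} gives $\sum_{a\ge2s_0}\|\one_ab^{0*}\!\cdot P\varphi\|_-^2\le cs_0$. Hence some $a_*\in[2s_0,\Lambda_*-2]$ satisfies
\begin{equation}\label{E:charge}
\|\one_{a_*}b^{0*}\!\cdot P\varphi\|_-=o(1).
\end{equation}

\medskip\noindent\emph{Step 2: localization.}
The range $[s_0-\Lambda^{0.99},s_0]$ contains at least $\Lambda^{0.98}/4$ disjoint windows $\one_{\mathrm w}=\sum_{s\le a<s+3g}\one_a$. By \eqref{E:l1}, $(\sum_a\|b\one_a\varphi\|)^2\le c\Lambda^{1.62}$. Using Minkowski's inequality and \eqref{E:enh}, we can pick a window with
\begin{equation}\label{E:window}
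\|\one_{\mathrm w}\varphi\|_+^2\le c\Lambda^{-0.98},\qquad\Big(\sum_a\|\one_{\mathrm w}b\one_a\varphi\|\Big)^2\le c\Lambda^{0.64}.
\end{equation}
Set $\kappa=\e^{-s}$. Split $\varphi=\varphi^{\mathrm h}+\varphi^{\mathrm w}+\varphi^{\mathrm l}$ into its high, window and low parts, made of the shells $a<s$, $s\le a<s+3g$ and $a\ge s+3g$.

Let $\vartheta(Y)=1-\theta_0(\diam Y/L)$. Let $\Theta(x;Y)$ be $\vartheta(Y\cup x)$ mollified radially in $x$ on the scale $L\e^{-g/2}$. Then $\Theta$ vanishes when $\diam(Y\cup x)>3L$, and $|\nabla\Theta|\le c/L$, $|\nabla^2\Theta|\le c\e^{g/2}/L^2$. We define
\[
v=\Theta\varphi^{\mathrm h},\qquad \varpi(Y)=\vartheta(Y)\varphi^{\mathrm l}(\bar y;Y)\quad\text{in degrees at least }2.
\]
Every claim in (ii) is then clear, except the bound on $\tn\varpi$.

We use two forms of Bernstein's inequality. First, $\tn{\sup_x|\one_aF|}\le c\|\one_aF\|_+$ for $a\ge1$, and $\nabla_x$ costs a factor $c\e^{-a}$ in this bound. Second:
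\begin{itemize}
\item[(B)] Suppose that a function has frequencies at most $\e^{-g/2}/L$ in one spatial variable. Restricting this variable to within $3L$ of another one multiplies the norm by at most $c\e^{-g/2}$.
\end{itemize}

Let $\varrho(x)=\min(1,|x|/L)+\e^{-g/2}$. A dyadic decomposition of $b^1$ shows that $\|\check b^1\|_{L^1}\le c\Lambda$, and that $\varrho\check b^1$ is negligible in $L^1$ and in $L^2$. The numbers $\Theta(x;Y)$, $\Theta(x;Y\cup y)$ and $\vartheta(Y\cup y)$ differ by at most $c\varrho(x-y)$. Put
\[
[F]=\tn{\,\|F(\cdot\,;Y)\|_{L^1}}+\|F\|.
\]
This norm controls $\|\one_aF\|_-$ for all $a$, $k$ and $\lambda$. By Young's inequality,
\begin{equation}\label{E:comm}
[\Theta b^{1*}\!\cdot F-b^{1*}\!\cdot\Theta F]+[(\Theta-\vartheta)b^{1*}\!\cdot F]\quad\text{is negligible if }\|F\|\le\Lambda,
\end{equation}
and $[b^{1*}\!\cdot F]\le\Lambda^c\|F\|$, for $F$ of degree at most $N$.

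Similarly, $\|b^1v-\Theta b^1\varphi^{\mathrm h}\|$ is negligible. Here we use the $L^2$ norm of $\varrho\check b^1$ on the shell $0$, and its $L^1$ norm together with the supremum in $x$ on the other shells. In positive degrees $\|b^1\varpi-\Theta b^1\varphi^{\mathrm l}\|$ is negligible too, because
\[
|\varpi(Y\cup y)-\Theta(x;Y)\varphi^{\mathrm l}(x;Y\cup y)|\le c\varrho(x-y)\sup_{x'}|\varphi^{\mathrm l}(x';Y\cup y)| .
\]
Finally, $\|\varphi^{\mathrm h}\nabla\Theta\|$ is negligible. So if we set, in positive degrees,
\[
h'=\Theta\big(e\cdot b^1+b^{1*}\!\cdot P\varphi^{\mathrm h}\big),\qquad j'=\Theta\big(P\varphi^{\mathrm h}+b^1\varphi^{\mathrm h}+b^1\varphi^{\mathrm l}\big),
\]
then
\begin{equation}\label{E:hj}
[h-h']\ \text{ and }\ \|j-j'\|\ \text{ are negligible.}
\end{equation}
By symmetry, the component of $b^1v$ of degree $0$ has the form $(d-1)e$. Up to a negligible term, $d-1=\la f,\varphi^{\mathrm h}\ra$. By \eqref{E:enh}, $|\la f,\varphi-\varphi^{\mathrm h}\ra|\le c\Lambda^{0.495}$. Thus (i) follows from \eqref{E:energy}.

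\medskip\noindent\emph{Step 3: the size of the potential.}
In positive degrees let $T=(|P|/(|P|+\tau))^{1/2}$. We have $T^2(1+\tau/|q|)\le\max(1,|P|/|q|)$. The dual of Lemma \ref{L:basic}(iii) then gives
\begin{equation}\label{E:T}
\|Tb\one_aF\|\le c\|\one_aF\|_+ .
\end{equation}
For $a\ge1$, the same holds with $b(q)$ replaced by any bounded kernel. We write $\mathsf a$ for annihilation with kernel $1$.

Lemma \ref{L:basic}(iii) also shows that, for $\rho\le1$, the norm of $T|P|^{-1}\one_{\{|P|\ge\rho\}}b^{0*}\!\cdot P\varphi$ is at most $\|\Psi^{1/2}P\varphi\|$, where
\[
\Psi(P)=\int_{|P+q|\ge\rho}\frac{|b(q)|^2\dd q}{|q||P+q|}\le c\Big(1+\log_+\frac1{|P|\vee\rho}\Big).
\]
Write $\hat P=P/|P|$. Equations \eqref{E:phi}, \eqref{E:energy} and \eqref{E:enh} now give
\begin{equation}\label{E:Tb}
\|T\one_{\{|P|\ge\e^{-s_0}\}}\hat P\cdot b\varphi\|\le c\sqrt{s_0},\qquad \|T\one_{\{|P|\ge1\}}\hat P\cdot b\varphi\|\le cs_0^{1/4}.
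\end{equation}
Let $\kappa'=\e^{-g/2}/L$. We claim that
\begin{equation}\label{E:trace}
\|T\one_{\{|P|\ge\kappa'\}}\mathsf a\varphi^{\mathrm l}\|\le c\sqrt{s_0}.
\end{equation}
The point is that $\hat P\cdot b(q)=-\hat U(P)/2\pi+O\big(|P+q|/(|P|\wedge1)\big)$, where $P+q$ is the total momentum before annihilation. There are three ranges.
\begin{itemize}
\item For $\kappa'\le|P|\le1$, start from the first bound in \eqref{E:Tb}. Remove $\varphi^{\mathrm h}+\varphi^{\mathrm w}$ using \eqref{E:T} and \eqref{E:l1}. On $\varphi^{\mathrm l}$ the $O$-term is $O(\e^{-g/2})$.
\item For $1<|P|\le M+1$, start from the second bound. The shell $0$ and the $O$-terms of the other shells contribute at most $c\sum_a\e^{-a}\|\one_a\varphi\|_+$. Dividing by $\hat U$, we see that $T\mathsf a(1-\one_0)\varphi$ has norm at most $c\Lambda^{1/10}s_0^{1/4}$ on this range. Then remove the shells $a<s+3g$ as before.
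\item For $|P|>M+1$, only $\one_{\{\tau>M\}}\varphi^{\mathrm l}$ contributes. Use \eqref{E:T} and the last bound in \eqref{E:l1}.
\end{itemize}

Now write $\varphi^{\mathrm l}=\sum_j\beta_j\varphi^{\mathrm l}$ with $\beta_j=|p_j|/\tau$. On the support of $\vartheta$, the $j$-th term can be evaluated at $x=y_j$ instead of $\bar y$, with negligible error. This gives a function of $Y$ whose Fourier transform lives on $\{\sum p_i=0\}$. That transform is obtained by integrating out the $j$-th momentum, as $\mathsf a$ does.

The part with $|p_j|<\kappa'$ is negligible after multiplication by $\vartheta$, by (B). On the rest, $\beta_j$ varies by a factor $1+O(\e^{-g/2})$ in the integration. So, up to a negligible term, $\varpi$ is $\vartheta$ times the function with Fourier transform $\sum_j\beta_jt_j$. Here $t_j$ is the Fourier transform of $\varphi^{\mathrm l}(y_j;Y)$, restricted to $\{|p_j|\ge\kappa'\}$. By convexity, $|\sum\beta_jt_j|^2\le\sum\beta_j|t_j|^2$. On $\{\sum p_i=0\}$, the weight $\beta_j$ is $T^2$ evaluated at the other momenta. Hence the integral of the right side is a fixed multiple of the square of the norm in \eqref{E:trace}. This completes the proof of (ii).

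\medskip\noindent\emph{Step 4: the error.}
Let $y'=h'-P\cdot j'$ and $\|F\|_L=\|(L^{-2}+|P|^2)^{-1/2}F\|$. Multiplication by $\Theta$ is bounded for this norm. Put $b^2=b^0-b^1$ and $\mathsf J=P\varphi+b\varphi$. Multiplying \eqref{E:phi} by $\Theta$ gives, in positive degrees,
\begin{align*}
y'={}&-\Theta\big(e\cdot b^2+b^{2*}\!\cdot P\varphi^{\mathrm h}+b^{0*}\!\cdot P\varphi^{\mathrm w}+b^{0*}\!\cdot P\varphi^{\mathrm l}\big)+\lambda_*\Theta\varphi+i\nabla\Theta\cdot\mathsf J\\
&+P\cdot\Theta\big(P\varphi^{\mathrm w}+b\varphi^{\mathrm w}+P\varphi^{\mathrm l}+b^2\varphi^{\mathrm h}+b^2\varphi^{\mathrm l}\big).
\end{align*}
By Lemma \ref{L:basic}(i), we may replace $b^2\varphi^{\mathrm l}$ by $(1-\chi_1(P))b\varphi^{\mathrm l}$ with negligible error. We sort the terms into three groups.

\emph{Negligible terms.} The following are negligible in $\|\cdot\|_L$.
\begin{itemize}
\item The term $\lambda_*\Theta\varphi$, and, by Lemma \ref{L:basic}(ii), the two terms involving both $b^2$ and $\varphi^{\mathrm h}$.
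\item By (B), the two terms involving $P\varphi^{\mathrm l}$, and the terms coming from the low parts of $\mathsf J$ and of $(1-\chi_1(P))b\varphi^{\mathrm l}$. For $\Theta b^{0*}\!\cdot P\varphi^{\mathrm l}$, note that $P\varphi^{\mathrm l}$ may first be restricted to $\{\diam(Y\cup x)\le3L\}$.
\item The term coming from the high part of $\mathsf J$. Indeed, that part is $P\cdot H$ with $\|H\|\le2\|\mathsf J\|/\kappa$, and we integrate by parts using the bound on $\nabla^2\Theta$.
\end{itemize}

\emph{Terms which are small in each shell.} By \eqref{E:window} and Lemma \ref{L:basic}(i), we have $\|P\varphi^{\mathrm w}+b\varphi^{\mathrm w}\|^2\le c\Lambda^{-0.37}$. Using also \eqref{E:comm}, $\|\one_a\Theta b^{1*}\!\cdot P\varphi^{\mathrm w}\|_-^2\le c\Lambda^{-0.38}$ for every $a$.

\emph{Slow terms.} What remains has one of the forms $\Theta H$, $P\cdot\Theta H'$ or $\nabla\Theta\cdot H'$, where $H$ and $H'$ live on $\{|P|\le2\kappa\}$. Here $H=-e\cdot b^2-b^{2*}\!\cdot P\varphi^{\mathrm w}$, and $H'$ is the window part of $(1-\chi_1(P))b\varphi^{\mathrm l}$ or of $i\mathsf J$. By \eqref{E:window}, $\|H\|_L^2+\|H'\|^2\le c\Lambda^{0.64}$. The parts of these terms on $\{|P|\ge\kappa\e^g\}$ are negligible.

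Altogether,
\begin{equation}\label{E:y'}
\|y'\|_L^2\le c\Lambda^{0.64},\qquad \|\one_ay'\|_-=o(1)\quad\text{for }a<s-g-1.
\end{equation}
For each $Y$, the distribution $y'(\cdot\,;Y)$ is supported within $3L$ of $\bar y=0$. Let $\hat y'(Q)$ be its Fourier transform in $x$. Testing against a bump function gives
\begin{equation}\label{E:lip}
\tn{\hat y'(Q)-\hat y'(0)}\le c|Q|L\,\|y'\|_L\qquad\text{for }|Q|\le10/L.
\end{equation}
Moreover $\hat y'(0)=\int h'\dd x$, and the term of degree $1$ vanishes by oddness. For $Q$ in the shell $a_*$, the factor $\e^{-iQ\cdot x}$ is negligibly close to $1$ on the support of $h'$. By \eqref{E:comm},
\[
\tn{\hat y'(0)}\le c\|\vartheta\one_{a_*}b^{1*}\!\cdot P\varphi^{\mathrm h}\|_-+o(1).
\]
In that shell, $b^{1*}\!\cdot P\varphi^{\mathrm h}=b^{0*}\!\cdot P(\varphi-\varphi^{\mathrm w}-\varphi^{\mathrm l})$. Note that $\vartheta$ commutes with $P$. The first two terms are $o(1)$ by \eqref{E:charge} and \eqref{E:window}. The third has degree at least $2$, and its created momentum is at most $2\kappa\e^{-3g}$, so $\vartheta$ makes it negligible by (B). Thus $\tn{\hat y'(0)}=o(1)$.

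Finally, return to $\lambda$ and to $P=k+Q$ with $|k|\le\e^{-g}/L$. By \eqref{E:hj}, we may replace $h-P\cdot j$ by $y'-k\cdot j'$, and $[k\cdot j']\le c|k|L\|j'\|$ is negligible. Then (iii) follows from \eqref{E:y'} for $a\le s+2g$, and from \eqref{E:lip} for larger $a$. The exceptional shells are those with $s-g-3\le a\le s+3g$.
\end{proof}

\subsection{An approximate resolvent}

We now join the corrector to an explicit expansion on the large scales.

\begin{proposition}\label{P:approx}
Let $\epsilon>0$. For $\lambda$ small enough and $|k|^2\le\lambda$, there exist $F\in\mathcal C$ and a number $D_k$ such that
\[
(\lambda-G_k)F=\lambda+D_k|k|^2+y,\qquad \la1,F\ra=1,\qquad \la1,y\ra=0,
\]
and
\[
\big|D_k-\sqrt{2\gamma\Lambda}\big|\le\epsilon\sqrt\Lambda,\qquad \lambda\|F-1\|^2+\|y\|_-^2\le\epsilon|k|^2\sqrt\Lambda .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: one choice of $\delta$.}
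Take $\kappa,d,v,\varpi$ from Proposition \ref{P:corr}. Let $w=\sum w_n$ be the expansion of Section 3 with this $d$, with $\rho_0=\sqrt\lambda$ and with $\rho_1=\kappa\e^{-4g}$. Denote its total momentum by $P'$. Then
\begin{equation}\label{E:w}
D(0)=\sqrt{2\gamma\Lambda}\,(1+O(\delta)),\qquad \|P'w\|^2+\|N_\ell^{1/2}P'w\|^2\le c|k|^2\delta^{-1/2}.
\end{equation}

We consider functions of two groups of variables: the momenta of $w$, and a \emph{cluster} with positions $Y$ and total momentum $Q$. Thus $P=P'+Q$. With $\zeta$ as in \eqref{E:zeta}, set
\[
\Pi=w\;\varpi^{P'}(Y)\,\e^{-iP'\cdot(x-\bar y)}\zeta(x-\bar y),\qquad F^\delta=w+\Gamma\big(w\,v^{P'}+\Pi\big).
\]
Here $\Gamma$ multiplies a kernel by $\prod\chi_1(q_i)$, the product being over the cluster. It is a contraction which commutes with $P$, and it gives the two groups disjoint ranges of momenta. On the cluster,
\begin{equation}\label{E:Gamma}
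b\,\Gamma=\Gamma b^1,\qquad b^{\chi_1^2*}\,\Gamma=\Gamma b^{1*}.
\end{equation}
The total momentum of $\Pi$ is that of $\zeta$, so it is at most $\e^{-\Lambda/2}$. By \eqref{E:w} and Proposition \ref{P:corr}(ii),
\begin{equation}\label{E:Pi}
\|\Pi\|_+^2+\|N_\ell^{1/2}\Gamma\Pi\|_+^2\le c|k|^2\delta^{1/2}.
\end{equation}
In particular $\lambda\|F^\delta-1\|^2=o(|k|^2\sqrt\Lambda)$.

On the support of $\varpi$, the factor $\e^{-iP'\cdot(x-\bar y)}\zeta(x-\bar y)$ is within $c\varrho(x-y)$ of $1$ for every $y\in Y$. So $b^1\Pi$ differs negligibly from $w\,b^1\varpi^{P'}$. Using \eqref{E:Gamma} and Proposition \ref{P:corr}(i), we find that $(G_k-\lambda)F^\delta$ is the sum of the following terms.

\begin{enumerate}
\item[(a)] The term $(-\lambda-d|P'|^2+A^{1-\chi_1^2})w$. By Proposition \ref{P:chain}, its component of degree $0$ is $-\lambda-|k|^2(D(0)+O(1))$. The rest has $\|\cdot\|_-^2\le cg|k|^2\delta^{-1/2}$.

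\item[(b)] The term $\Gamma\big(w\,(h^{P'}-P\cdot j^{P'})\big)$. Apply Proposition \ref{P:corr}(iii) with $P'$ in place of $k$. Use \eqref{E:star1} on the exceptional shells and \eqref{E:star2} on the others. This gives $\|\cdot\|_*^2=o(|k|^2\sqrt\Lambda)$.

\item[(c)] The error just made in $b^1\Pi$, and the remaining terms coming from $wv^{P'}$. The latter are
\[
\Gamma\big(-\lambda-P\cdot P'+b^{1*}\!\cdot P'\big)(wv^{P'}),\qquad A_+^{1-\chi_1^2}\Gamma(wv^{P'}),
\]
and the annihilation of a momentum of $w$. They are negligible in $\|\cdot\|_-$ compared with $|k|$. This follows from Lemma \ref{L:basic}, since $|P'|\le2\kappa\e^{-4g}$ and $\|v\|\le\Lambda/\kappa$.

\item[(d)] The term $(A_+-\la P\ra^2)\Gamma\Pi$. Use \eqref{E:noN} for created momenta above $\kappa\e^{-g}$, and Lemma \ref{L:basic}(i) for the others. There are at most $c\log(1/\delta)$ nonempty blocks, so \eqref{E:Pi} and \eqref{E:star2} give $\|\cdot\|_*^2\le c\delta^{1/4}|k|^2\sqrt\Lambda$.

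\item[(e)] The term $\sum_\ell\alpha_\ell$, where $\alpha_\ell$ is the part of $A_-\Gamma\Pi$ which annihilates a momentum of $w$ in the $\ell$-th block.
\end{enumerate}

By Lemma \ref{L:basic}(i) and \eqref{E:Pi}, $\|\alpha_\ell/|P|\|^2\le c\Lambda|k|^2\delta^{1/2}$. Since $d^2$ is comparable to $s_0$, a momentum $p$ of $w$ in the $\ell$-th block satisfies
\begin{equation}\label{E:block}
c^{-1}4^\ell s_0\le\log(1/|p|)\le\min(\Lambda,c\,4^\ell s_0).
\end{equation}
So $\alpha_\ell$ lives on $\{\log(1/|P|)\ge c^{-1}4^\ell s_0\}$. By Lemma \ref{L:dress}, the function $o_\ell=O(\alpha_\ell/I(P))$ satisfies
\begin{equation}\label{E:alpha}
\|o_\ell\|_+^2+\|\alpha_\ell+Ao_\ell\|_-^2\le c\,2^{-\ell}|k|^2\sqrt\Lambda .
\end{equation}
This error is not small, but the constant does not depend on $\delta$.

\medskip\noindent\emph{Step 2: almost orthogonality.}
Fix a small $\delta$ and an integer $m$. Perform Step 1 with $\delta^j$ in place of $\delta$, for $1\le j\le m$, and mark the resulting objects with $j$. Let $\ell_0$ be the largest integer with $4^{\ell_0}\le\delta^{-1/2}$. Let $Z_j$ be one of the functions
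\[
\la P\ra o_{j,\ell},\qquad \la P\ra^{-1}(\alpha_{j,\ell}+Ao_{j,\ell}),\qquad \ell\le\ell_0,
\]
with the negligible errors of Lemma \ref{L:dress} discarded. We claim that $|k|^{-2}\la Z_i,Z_j\ra$ is negligible for $i<j$.

Let $\mathcal D$ be the set of configurations which have a nonempty subfamily $\mathcal S$ with these three properties:
\begin{itemize}
\item $\mathcal S$ contains all but at most $2\log^2\Lambda$ of the momenta;
\item every momentum in $\mathcal S$ has size at least $\kappa_i\e^{-g}$;
\item the sum of the momenta in $\mathcal S$ has size at most $\kappa_i\e^{-3g}$.
\end{itemize}
Then $Z_i$ is supported in $\mathcal D$, because its cluster is such a subfamily. It is therefore enough to bound $\|\one_{\mathcal D}Z_j\|$.

Write the $n$ momenta of the cluster of $Z_j$ as $Q/n$ plus relative momenta. The kernel of $\Pi_j$ is then the product of $w$, of the Fourier transform of $\varpi_j^{P'}$ at the relative momenta, and of $\hat\zeta(P)$, up to a constant. By tameness, $Z_j$ has in each degree an unsymmetrized kernel bounded by a sum of terms
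\[
\e^{c\log^2\Lambda}\,|k|\;|\hat\varpi_j|\;H(P_0)\prod_{p}\frac{\hat U(p)}{|p|+\sqrt\lambda}.
\]
The product is over the at most $2\log^2\Lambda$ momenta outside the cluster. The variable $P_0$ is the total momentum of $\alpha_{j,\ell}$, so it is a translate of $Q$. The function $H$ is the convolution of $|\hat\zeta|$ with $|p|^{-1}$ restricted to the range \eqref{E:block}. Thus $\int H^2\le c\Lambda$. For $\delta$ small, we also have $\sup H\le c\exp(c\delta^{j-1/2}\Lambda)\le\kappa_i^{-1/2}$.

Fix $\mathcal S$ and integrate the square of this bound. If $\mathcal S$ meets the cluster, then $Q$ is confined, given the other variables, to a disc of radius $N\kappa_i$. This gains a factor $N^2\kappa_i$. If $\mathcal S$ misses the cluster, first integrate $Q$ freely. One of the remaining momenta has size at least $\kappa_i\e^{-g}$ and is confined to a disc of radius $\kappa_i\e^{-3g}$. This gains a factor $\e^{-4g}$. The other integrals, the choice of $\mathcal S$ and the symmetrization cost $\exp(c\log^3\Lambda)$ in total. The claim follows.

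\medskip\noindent\emph{Step 3: averaging.}
Let $\bar F=m^{-1}\sum_jF^{\delta^j}$, and let $h$ be the part of $(G_k-\lambda)\bar F$ of positive degree. We use Step 2 and \eqref{E:alpha} for the terms with $\ell\le\ell_0$, and the triangle inequality for all the others. This gives
\[
\|h\|_*^2\le c\big(m^{-1}+\delta^{1/4}+o(1)\big)|k|^2\sqrt\Lambda .
\]
Take $o$ nearly attaining the infimum in $\|h\|_*$, and put $F=\bar F+o$. Then $y=\la P\ra^2o-(h+Ao)$, which has no component of degree $0$. It remains to choose $m$ large and $\delta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

\emph{Finite dimensional distributions.}
By Lemma \ref{L:res} and Proposition \ref{P:approx},
\begin{equation}\label{E:R1}
\lambda\big\|(\lambda+D_k|k|^2)R1-1\big\|^2=\lambda\|F-1-Ry\|^2\le2\epsilon|k|^2\sqrt\Lambda .
\end{equation}
Take $\lambda=1/T$ and $k=zT^{-1/2}(\log T)^{-1/4}$ for fixed $z\in\R^2$, and let $\epsilon\to0$ slowly. Then $TD_k|k|^2\to\varkappa=\sigma^2|z|^2/2$, and $u_T=(1+\varkappa)\lambda R1\to1$ in $L^2$.

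The operators $\mathcal P_th=\E(\e^{ik\cdot X_{Tt}}h(\eta_{Tt})\mid\omega)$ form a contraction semigroup on $L^2$. Its generator maps $u_T$ to $u_T-1-\varkappa$. Differentiating $\e^{\varkappa t}\mathcal P_tu_T$, we get $\mathcal P_t1\to\e^{-\varkappa t}$ in $L^2$. Products of such operators, applied to $1$, are the conditional characteristic functions of successive increments of $X$. This proves the convergence of the finite dimensional distributions, conditionally on $\omega$ in probability, and hence also unconditionally.

\medskip\noindent\emph{Mean square displacement.}
Let $\mathsf g=\la1,R1\ra$ and $x=1-\lambda\mathsf g$. By Lemma \ref{L:res}, $\|R^*1-\mathsf g\|_+^2\le\mathsf g-\lambda\mathsf g^2\le x/\lambda$. Pairing the equation for $F$ with $R^*1$ gives
\[
\big|x-D_k|k|^2\mathsf g\big|\le\big(\epsilon x|k|^2\sqrt\Lambda/\lambda\big)^{1/2}.
\]
By stationarity, all moments of $X_t$ grow at most polynomially. We may thus divide this inequality and \eqref{E:R1} by $|k|^2$, and let $k\to0$ along a unit vector $e$. With $\phi(\omega)=\int_0^\infty\e^{-\lambda t}\E(e\cdot\eta_t(0)\mid\omega)\dd t$, we obtain
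\begin{equation}\label{E:laplace}
\lambda^2\int_0^\infty\e^{-\lambda t}\,\E(e\cdot X_t)^2\dd t\sim2\sqrt{2\gamma\Lambda},\qquad \lambda\|\phi\|^2=o(\sqrt\Lambda).
\end{equation}
As in \cite{KV}, the process
\[
e\cdot X_t+\phi(\eta_t)-\phi(\eta_0)-\lambda\int_0^t\phi(\eta_s)\dd s
\]
is a martingale with stationary increments, so its variance is $c_\lambda t$ for some $c_\lambda$. It differs from $e\cdot X_t$ by at most $(2+\lambda t)\|\phi\|$ in $L^2$. By \eqref{E:laplace}, $c_\lambda\sim2\sqrt{2\gamma\Lambda}$. Taking $\lambda=1/t$ proves \eqref{E:msd}.

\medskip\noindent\emph{Tightness.}
We use forward and backward martingales; see \cite[Chapter 2]{KLO}. Let $k=0$ and $\lambda=1/T$. Since $R^*=JRJ$, the process $(-\eta_{T-t})_{t\le T}$ has the same law as $(\eta_t)_{t\le T}$. Let $y$ be real and of finite degree, and put $H=\la P\ra^{-2}y$. Adding It\^o's formulas for $H$ in the two directions of time gives
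\begin{equation}\label{E:fb}
\int_0^ty(\eta_s)\dd s=\tfrac12\big(\mathsf M_t+\mathsf M^*_T-\mathsf M^*_{T-t}\big)+\lambda\int_0^tH(\eta_s)\dd s .
\end{equation}
Here $\mathsf M$ and $\mathsf M^*$ are continuous martingales whose brackets grow at rate $2|\nabla H|^2$, with $\nabla=iP$. In particular,
\begin{equation}\label{E:max}
\E\sup_{t\le T}\Big|\int_0^ty(\eta_s)\dd s\Big|^2\le cT\|y\|_-^2 .
\end{equation}
For $y=e\cdot\omega(0)$, the function $H$ is Gaussian and $\|y\|_-^2\le c\log T$. The Burkholder--Davis--Gundy inequality then gives $\E\sup_{t\le T}|X_t|^4\le c(T\log T)^2$. Apply this to each cell of the grid of mesh $T/\log^2T$ in $[0,T]$. The largest oscillation of $X$ over a cell is then $o(T^{1/2}\Lambda^{1/4})$ in probability. So it suffices to approximate $X$ on this grid by processes which are tight after rescaling.

Use \eqref{E:lin} with $\rho_0=\sqrt\lambda\,\e^g$, multiplied by $-i$. It gives real functions with
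\[
e\cdot\omega(0)=-G_0w+y+y_0 .
\]
The term $y_0$ collects the truncation error and the momenta below $\rho_0$ in degree $1$, so that $\|y_0\|_-^2\le cg$. Moreover $\|w\|_+^2+\|y\|_-^2\le c\sqrt\Lambda$, and both $\nabla w$ and $\nabla H$ are tame.

After rescaling, $B$ and the integral of $y_0$ vanish, the latter by \eqref{E:max}. The integral of $-G_0w$ is a martingale plus $w(\eta_0)-w(\eta_t)$. This last term vanishes on the grid, since $\|w\|\le cT^{1/2}\Lambda^{1/4}\e^{-g}$. For the integral of $y$ we use \eqref{E:fb}, whose last term is tight by Cauchy--Schwarz.

We are left with continuous martingales whose brackets grow at rate $2|\nabla w|^2$ or $2|\nabla H|^2$. These rates have mean at most $c\sqrt\Lambda$. Let $\Xi$ be one of them minus its mean. By the product formula for Wiener integrals, $\Xi$ has degrees between $1$ and $2\log^2\Lambda$, and its kernels are bounded by $\exp(c\log^3\Lambda)\prod\mu(q_i)$. Hence
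\[
\lambda\|\Xi\|_-^2\le\exp(c\log^3\Lambda)\,\lambda/\rho_0^2,
\]
which is negligible. By \eqref{E:max}, the rescaled brackets are uniformly close in probability to linear functions with bounded slopes. The rescaled martingales are therefore tight on $[0,1]$. Stationarity of the increments extends tightness to every compact interval, and the theorem is proved. \qed

\end{document}
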